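\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\title{Ascent of the resolution property for stacks with finite stabilisers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\newtheorem{mythm}{Theorem}
\newtheorem{mylem}{Lemma}
\newtheor{}
\newtheorem{myprop}{Proposition}
\newtheorem{mycor}{Corollary}
\newtheorem{mydef}{Definition}
\newtheorem{myrem}{Remark}
\def\Q{\mathbb{Q}} \def\F{\mathbb{F}} \def\Gm{\mathbb{G}_m}
\def\cO{\mathcal{O}} \def\cB{\mathcal{B}} \def\cF{\mathcal{F}}
\def\cG{\mathcal{G}} \def\cH{\mathcal{H}} \def\cI{\mathcal{I}}
\def\cN{\mathcal{N}} \def\cR{\mathcal{R}} \def\cT{\mathcal{T}}
\def\cD{\mathcal{D}}
\def\rk{\operatorname{rk}} \def\Spec{\operatorname{Spec}}
\def\Hom{\operatorname{Hom}} \def\Ext{\operatorname{Ext}}
\def\Sym{\operatorname{Sym}} \def\Br{\operatorname{Br}}
\def\GL{\mathrm{GL}} \def\St{\mathrm{St}}
\def\sHom{\mathcal{H}om} \def\mv{\rightsquigarrow}
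\begin{document}
\maketitle
\begin{abstract}
We prove that the resolution property ascends along every separated quasi-finite
morphism of algebraic stacks with finite stabilisers. The morphism need not be
representable or flat, and no smoothness, tameness or projectivity is assumed.
In particular, a stack with finite inertia is a global quotient as soon as its
coarse moduli space has the resolution property, and the Brauer map is surjective
for every stack with finite stabilisers and the resolution property.
The results hold in equal and in mixed characteristic.
\end{abstract}

Throughout, a \emph{stack} is an algebraic stack of finite type over a fixed
noetherian ring, with quasi-finite and separated diagonal. Its stabilisers are
finite group schemes. They may be non-reduced, and their order may be divisible by
the residue characteristic. Vector bundles have constant finite rank.

\section{Introduction}
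A stack has the \emph{resolution property} if each of its coherent sheaves is a
quotient of a vector bundle. By the theorem of Totaro \cite{Tot} and Gross
\cite{Gross}, this holds if and only if the stack is the quotient of a quasi-affine
scheme by some $\GL_N$. Its diagonal is then affine.

The resolution property passes from $Y$ to $X$ along a quasi-affine morphism
$X\to Y$, hence along a representable, separated and quasi-finite one. We ask what
happens when the morphism is not representable. There are two basic cases: the map
from a stack to its coarse moduli space, and a gerbe with finite inertia. The first
is the problem, studied by Edidin, Hassett, Kresch and Vistoli \cite{EHKV}, of
recognising quotient stacks. They showed that the second contains Grothendieck's
question \cite{Gro}: is the group $\Br(Y)$ of classes of Azumaya algebras equal to
$\Br'(Y)=H^2(Y,\Gm)_{\mathrm{tors}}$?

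Let us recall the earlier work. Gabber proved $\Br=\Br'$ for a separated union of
two affine schemes \cite{Gab}, and later for a scheme with an ample line bundle; a
proof of the latter is given by de Jong in \cite{dJ}. Kresch and Vistoli \cite{KV}
deduced that smooth separated generically tame Deligne--Mumford stacks with
quasi-projective coarse space are quotient stacks. Bragg, Hall and Mathur
\cite{BHM} removed the tameness assumption. Without an ample line bundle, the main
results concern surfaces and spaces close to them: see Schr\"oer \cite{Sch} and
Mathur \cite{Ma1,Ma2}. Mathur points out in both papers that Grothendieck's question
is open even for smooth separated complex threefolds.

Our result is the following.
\begin{mythm}
Let $f:X\to Y$ be a separated quasi-finite morphism of stacks, not necessarily
representable. If $Y$ has the resolution property, then so does $X$.
\end{mythm}
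\begin{mycor}
$(1)$ A stack with finite inertia whose coarse moduli space has the resolution
property is the quotient of a quasi-affine scheme by some $\GL_N$.
\\
$(2)$ A gerbe with finite relative inertia over a stack with the resolution
property has the resolution property.
\\
$(3)$ If a stack $Y$ has the resolution property, then $\Br(Y)=\Br'(Y)$.
\end{mycor}
Part (3) applies to $[W/\GL_N]$ for any action with finite stabilisers on a
quasi-affine scheme $W$. It also applies to every smooth separated variety, since
such a variety has an ample family of line bundles.

We construct a vector bundle on $X$ all of whose fibres are multiples of the regular
representation of the stabiliser. We call such bundles \emph{regular}. By noetherian
induction, one has a regular bundle $F$ over an open substack $U\subset Y$, and
another one, $G$, over an \'etale neighbourhood $V$ of a generic point of
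$Y\smallsetminus U$. The problem is to make them agree on the overlap. The overlap is
not affine, so equality in $K$-theory does not give an isomorphism of multiples, as
it does in the argument of \cite{Gab}.

Call a bundle on the overlap \emph{extendable} if it extends over $U$ after tensoring
with a non-zero bundle on $Y$. The proof consists of three statements.

\paragraph{}
\textbf{Property A} (Self-extensions)
\\
If $B$ is extendable and $0\to B\to E\to B\to 0$ is exact, then $E$ is extendable
(cf.\ Proposition 1).

\textbf{Property B} (Grothendieck classes)
\\
(1) One can choose $F$ and $G$ with the same Grothendieck class on the overlap
(cf.\ Proposition 2).
\\
(2) Each of them then has a finite resolution by sums of copies of the other
(cf.\ Proposition 3).

\textbf{Property C} (Cancellation)
\\
In this situation $G$ is extendable (cf.\ Proposition 4).

\paragraph{}
Property A replaces the ample line bundle. Its proof uses an exterior algebra, on
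which multiplication by a nowhere vanishing vector is exact. Property C is deduced
from it by taking a self-extension of the sum of all syzygies and cosyzygies of $F$.

Several ingredients are classical. Regular bundles are a special kind of the
generating sheaves of Olsson and Starr \cite{OS}. The normalisation of classes by
tensor powers follows the spirit of the arguments of Hoobler and Gabber (see
\cite{Gab}). The map in Lemma 4 is a differential of the complexes of Buchsbaum and
Rim \cite{BR}, and the use of Koszul complexes in Proposition 3 comes from Thomason
and Trobaugh \cite{TT}.

Section two introduces regular bundles and the neighbourhoods used in the induction.
Section three proves Property A and section four proves Property B. Section five
proves Property C and concludes.

\section{Definition of regular vector bundles}
In this section, we collect the local properties of regular bundles. We also
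construct an auxiliary bundle which will compensate for the lack of tameness.

\begin{mydef}
A vector bundle on a stack is regular if its fibre at every geometric point is a
direct sum of copies of the regular representation of the stabiliser.
\end{mydef}
We call such representations \emph{free}. They are both projective and injective.
Regularity is preserved by duals, extensions, tensor products with arbitrary bundles
and representable pull-backs. By the Krull--Schmidt theorem, it is also preserved by
kernels of surjections between regular bundles.

\begin{mydef}
A stack $T$ is elementary if there is a finite flat surjective morphism $p:T_0\to T$
with $T_0$ an affine scheme.
\end{mydef}
An elementary stack has finite diagonal. Its coarse space is $\Spec A$ with
$A=\Gamma(T,\cO)$, and $T_0$ is finite over $\Spec A$. In particular the principal
opens $T_a$, $a\in A$, form a basis of its topology. A stack which is affine over an
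elementary stack is elementary.

\begin{mylem}
Let $T$ be elementary. Then $T$ carries a non-zero regular bundle, and any such
bundle $E$ has the following properties.
\\
$(1)$ $H^i(T,E\otimes\cF)=0$ for $i>0$ and $\cF$ quasi-coherent. In particular
$\Hom(E,-)$ is exact.
\\
$(2)$ Every coherent sheaf is a quotient of some $E^{\oplus n}$.
\\
$(3)$ If a bundle $E'$ has a free fibre at a point $t$ and $\rk E'\le\rk E$, there is
a map $E\to E'$ which is surjective near $t$.
\end{mylem}
\begin{proof}
A geometric fibre of $p$ is a finite scheme on which the stabiliser acts freely. Its
ring of functions is an iterated extension of regular representations, hence free.
So $p_*\cO$ has free fibres. Taking multiples on the connected components makes its
rank constant.

For (1) we may assume $\cF$ coherent. The \v Cech complex of $p$ computes cohomology
and consists of finite $A$-modules. By the Artin--Rees lemma, the completion of
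$H^i(T,E\otimes\cF)$ at a maximal ideal $\mathfrak m$ is
$\varprojlim H^i(T,E\otimes\cF/\mathfrak m^n\cF)$. The sheaf $\cF/\mathfrak m^n\cF$
is an iterated extension of sheaves on the residual gerbe over $\mathfrak m$. There
the vanishing can be checked over an algebraically closed field, where the tensor
product of a free representation with any representation is injective.

By (1), a map from $E$ to a coherent sheaf, given on the residual gerbe of a point,
lifts over the corresponding local ring of $A$. By Nakayama's lemma it is therefore
enough to prove (2) and (3) on a residual gerbe. After a finite extension of its
field, every representation is a quotient of a free one, and $E'$ is a direct summand
of $E$. Both facts descend, the second by the Krull--Schmidt theorem.
\end{proof}

For a morphism $f:X\to Y$ and a stack $V$ over $Y$, we write $X_V=X\times_YV$.

\begin{mylem}
Let $f:X\to Y$ be proper and quasi-finite, and assume that $Y$ has affine diagonal.
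Let $Z\subset Y$ be a reduced closed substack and $z$ a generic point of $Z$. There
are an affine \'etale morphism $j:V\to Y$ and a point $v$ over $z$ such that $V$ and
$X_V$ are elementary and $j^{-1}(Z)\to Z$ is an open immersion.
\end{mylem}
\begin{proof}
We use the following theorem of Hall and Rydh \cite[Theorem 4.1]{HR}. Every stack
has a representable separated \'etale cover by an elementary stack, such that each
point has a preimage with the same residual gerbe.

Let $j:V\to Y$ be such a cover and let $v$ be such a preimage of $z$. The pull-back of
$V$ to an affine scheme over $Y$ is an algebraic space with a finite flat cover by an
affine scheme, so it is affine. Hence $j$ is affine.

Let $A^h$ be the henselisation of $\Gamma(V,\cO)$ at the image of $v$, and let $X^h$
be the corresponding base change of $X_V$. It is proper and quasi-finite over $A^h$.
The same theorem gives a quasi-finite flat surjection $T\to X^h$ with $T$ affine.
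Write $T=T_1\sqcup T_2$, where $T_1$ is finite over $A^h$ and $T_2$ has empty closed
fibre. Then $T_1\to X^h$ is finite and flat. It is surjective, since its image is open
and contains the closed fibre. This cover descends to an \'etale neighbourhood of
the image of $v$ with the same residue field. After this base change, $V$ and $X_V$
are both elementary.

Finally, the section of $j^{-1}(Z)\to Z$ over the residual gerbe of $z$ spreads out to
a neighbourhood of $z$ in $Z$. Its image is open in $j^{-1}(Z)$. It remains to replace
$V$ by a sufficiently small principal neighbourhood of $v$.
\end{proof}

\begin{mylem}
If $Y$ has the resolution property and $z$ is a point of $Y$, there is a non-zero
vector bundle $R$ on $Y$ whose geometric fibre at $z$ is free.
\end{mylem}
\begin{proof}
Let $H$ be the stabiliser over an algebraically closed field $k$. By the
Totaro--Gross theorem there is a bundle whose fibre is a faithful representation of
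$H$. Replacing it by a multiple, we get a bundle $E$, of rank $N$ say, such that $H$
acts freely on a dense open subset of $\mathbb A=\Spec\Sym(E_z)$.

Let $S_m(E)$ be the Schur functor of highest weight $(m-1)(N-1,\dots,1,0)$. Its
character is $\prod_{i<j}(x_i^m-x_j^m)/(x_i-x_j)$. The character of
$S_m(E\oplus\cO)$ is therefore divisible, in the representation ring of $\GL_N$, by
Bott's class
$$\vartheta^m(E)=\prod_i(1+x_i+\dots+x_i^{m-1}).$$
Let $n$ be the order of $\pi_0=H/H^0$. In characteristic zero, $\vartheta^n$ vanishes
at every element $h\ne1$ of $H$. So a multiple of $S_n(E\oplus\cO)$ has a free fibre
at $z$. From now on, assume that $k$ has characteristic $p>0$.

We first show that some $S_m(E_z)$ is projective. The subgroup $H\subset\GL_N$
spreads out to a finite flat subgroup scheme over a finitely generated
$\F_p$-subalgebra of $k$. A representation which is projective at a closed point of
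this algebra is projective at the generic point. We may thus assume
$k=\overline{\F}_p$. Then $H$ is contained in
$\widetilde H=(\GL_N)_e\rtimes\GL_N(\F_{p^e})$ for some $e$, where $(\GL_N)_e$ is the
$e$-th Frobenius kernel. The module $S_{p^{2e}}(E_z)$ is the Steinberg module
$\St_{2e}=\St_e\otimes\St_e^{[e]}$. The first factor is projective for $(\GL_N)_e$
\cite[II.3.18, II.10.2]{Jan}. The second is trivial on $(\GL_N)_e$ and projective for
$\GL_N(\F_{p^e})$ \cite[Chapter 9]{Hum}. By the Hochschild--Serre spectral sequence,
$\St_{2e}$ is projective for $\widetilde H$, hence for $H$.

We return to an arbitrary $k$ and work in the Grothendieck ring of all
finite-dimensional representations of $H$. Let $q$ be a power of $p$ such that the
$q$-th Frobenius kills $H^0$. The fibres of the Frobenius
$\mathbb A\to\mathbb A^{(q)}$ give a flat family of representations of $H^0$, whose
composition factors are constant. The general member is free, and the member at the
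origin has class $\vartheta^q(E_z)$. So the restriction of $\vartheta^q(E_z)$ to
$H^0$ is a multiple of the regular class.

The twist $E_z^{(q)}$ is a faithful representation of $\pi_0$. By Brauer characters,
$\vartheta^n(E_z^{(q)})$ is a rational multiple of $[k[\pi_0]]$. Multiplying by
$[k[\pi_0]]$ amounts to restricting to $H^0$ and inducing back. Hence
$$\vartheta^{nq}(E_z)=\vartheta^q(E_z)\,\vartheta^n(E_z^{(q)})$$
is a rational multiple of $[k[H]]$. The multiples of $[k[H]]$ form an ideal, so the
same is true of the class of $S_{nq}(E_z\oplus k)$.

The tensor product of a projective representation with another representation depends
only on the class of the latter. So we can take for $R$ a multiple of
$S_m(E)\otimes S_{nq}(E\oplus\cO)$.
\end{proof}

\section{Self-extensions of a vector bundle}
In this section, we fix the notation for the inductive step and prove Property A.

Until the end of Proposition 4, $Y$ has the resolution property, and $f:X\to Y$ is
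proper, quasi-finite and a universal homeomorphism. Let $U\subsetneq Y$ be open, with
reduced complement $Z$, and let $z$ be a generic point of $Z$. Take $j:V\to Y$ and $v$
as in Lemma 2. Replacing $Y$ by $U\cup j(V)$, we assume that $j$ is an isomorphism
over $Z$. We put
$$V^\circ=j^{-1}(U),\qquad X^\circ=X_{V^\circ},$$
and assume that $X^\circ$ is not empty. Pull-backs of bundles are omitted from the
notation.

By \emph{shrinking} $V$ we mean replacing it by a principal neighbourhood of $v$, and
$Y$ by $U\cup j(V)$. This does not change $U$. Take $R$ as in Lemma 3. By Lemma 1(3),
after replacing $R$ by a multiple and shrinking, $R$ is regular on $V$. For the same
reason, given a bundle $M$ on $Y$, one can shrink $V$ so that
\begin{equation}\label{absorb}
R\otimes M\cong R^{\oplus\rk M}\quad\text{on }V.
\end{equation}

\begin{mydef}
A regular bundle $B$ on $X^\circ$ is extendable if there is a non-zero bundle $M$ on
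$Y$ such that $B\otimes M$ is the restriction of a regular bundle on $X_U$.
\end{mydef}
Extendable bundles are stable under direct sums, duals and tensor products with
bundles on $U$. If $B^{\oplus n}$ is extendable for some $n\ge1$, so is $B$. If
$B\otimes R\cong B'\otimes R$ and $B$ is extendable, so is $B'$.

\begin{myprop}
Let $0\to B\to E\to B\to0$ be exact on $X^\circ$. If $B$ is extendable, so is $E$.
\end{myprop}
\begin{proof}
After tensoring the sequence with a bundle on $Y$, we may assume that $B$ is a regular
bundle on $X_U$. Put $\cH=\sHom(B,B)$, and let $h\in H^1(X^\circ,\cH)$ be the class of
the sequence. For a quasi-coherent sheaf $\cN$ on $Y$ with $\Lambda^k\cN=0$ for large
$k$, consider the sheaf of groups
$$\cG(\cN)=1+\cH\otimes\Lambda^{\ge1}\cN\ \subset\ \cH\otimes\Lambda^\bullet\cN$$
on $X_U$. It has a finite central filtration with quotients
$\cH\otimes\Lambda^k\cN$. A section $\theta\in\Gamma(V,\cN)$ has square zero in the
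exterior algebra. So $\varphi\mapsto1+\varphi\otimes\theta$ is a homomorphism
$\cH\to\cG(\cN)$ on $X^\circ$. We denote by $h_\theta\in H^1(X^\circ,\cG(\cN))$ the
image of $h$.

\emph{Step 1.} Let $\cB=j_*\cO_V$, a flat quasi-coherent algebra. Let
$V^{(k)}\subset V\times_Y\dots\times_YV$ be the complement of all the diagonals. It is
open and closed, since $j$ is \'etale and separated. Put
$C_k=V^{(k)}/\mathfrak S_k$. It is empty for large $k$. For $k\ge2$ it lies over $U$,
since $j$ is an isomorphism over $Z$. The stack $X_{V^{(k)}}$ is affine over $X_V$, so
it is elementary. Hence so are $X_{C_k}$ and $X_{C_k\times_YV}$.

For a flat module, the kernel of $\cB^{\otimes k}\to\Lambda^k\cB$ is the sum, over all
transpositions, of the tensors fixed by that transposition. Indeed this is clear for
a free module, and a flat module is locally a filtered colimit of free ones. It
follows that the symmetric tensors act on $\Lambda^k\cB$. It also follows that the
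factors of $\cB^{\otimes k}$ supported on a diagonal map to zero. Thus $\Lambda^k\cB$
is the direct image of a quasi-coherent sheaf on $C_k$. In particular it vanishes for
large $k$. Since $\cH$ is regular, Lemma 1(1) gives
\begin{equation}\label{vanish}
H^i(X_U,\cH\otimes\Lambda^k\cB)=H^i(X^\circ,\cH\otimes\Lambda^k\cB)=0
\qquad(i\ge1,\ k\ge2).
\end{equation}

\emph{Step 2.} Let $\theta\in\Gamma(V,\cB)=\Gamma(V\times_YV,\cO)$ be the idempotent
of the diagonal. We claim that $h_\theta$ comes from $H^1(X_U,\cG(\cB))$. We have
$$H^1(X_U,\cH\otimes\cB)=H^1(X^\circ,\cH),$$
$$H^1(X^\circ,\cH\otimes\cB)=H^1(X^\circ,\cH)\oplus H^1(X_{V^{(2)}},\cH),$$
and the last summand is zero by Lemma 1(1). So $h$, viewed in the first group,
restricts to $h\otimes\theta$. By \eqref{vanish} with $i=2$, it lifts along the
central filtration to $H^1(X_U,\cG(\cB))$. By \eqref{vanish} with $i=1$, the map
$H^1(X^\circ,\cG(\cB))\to H^1(X^\circ,\cH\otimes\cB)$ is injective. So this lift
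restricts to $h_\theta$.

\emph{Step 3.} The sheaf $\cB$ is the filtered union of its coherent subsheaves, and
$\cG$ commutes with this colimit. The torsors in question are trivial on affine smooth
covers. Their cocycles, and the isomorphism between them over $X^\circ$, involve only
finitely many sections. So there is a coherent $\cB_0\subset\cB$ with
$\theta\in\Gamma(V,\cB_0)$ such that $h_\theta$ comes from $H^1(X_U,\cG(\cB_0))$.

By the resolution property, there are a bundle $N$ on $Y$ and a surjection
$N^\vee\to\cB_0^\vee$. It gives a map $\cB_0\to N$. Restriction to the diagonal is a
linear form on $\cB_0|_V$ with value $1$ on $\theta$, and this form lifts locally to
$N^\vee$. So the image of $\theta$ in $N$, still denoted by $\theta$, vanishes nowhere
on $V$.

We now have a $\cG(N)$-torsor on $X_U$ which restricts to $h_\theta$. Twisting
$B\otimes\Lambda^\bullet N$ by it gives a bundle $\widetilde E$ on $X_U$. It is an
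iterated extension of the $B\otimes\Lambda^kN$, hence regular.

On $V$, the complex $(R\otimes\Lambda^\bullet N,\ \theta\wedge)$ is exact and its
kernels are regular. It splits by Lemma 1(1). So
$R\otimes\Lambda^\bullet N\cong M'\oplus M'$ for some bundle $M'$ on $V$, where
$\theta\wedge$ maps the first copy identically onto the second and kills the second.
Hence $\widetilde E\otimes R\cong E\otimes M'$ on $X^\circ$, and
$$(\widetilde E\otimes R)^{\oplus2}\cong E\otimes(R\otimes\Lambda^\bullet N).$$
As $R\otimes\Lambda^\bullet N$ is a bundle on $Y$, this finishes the proof.
\end{proof}

\section{Grothendieck class of a regular bundle}
In this section, we prove Property B. We denote by $K^\circ$ the Grothendieck group of
the exact category of regular bundles on $X^\circ$. The tensor product makes it a
commutative ring, possibly without unit. We begin with a substitute for Serre's
splitting theorem.

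\begin{mylem}
Let $A,B$ be regular bundles on $X_U$ with $\rk A\ge\rk B$, and let $\eta>0$. There
are non-zero bundles $M_1,M_2$ on $Y$ with $\rk M_1\le(1+\eta)\rk M_2$ and a surjection
$A\otimes M_1\to B\otimes M_2$.
\end{mylem}
\begin{proof}
Choose a non-zero bundle $N$ on $Y$ whose restriction to $U$ surjects onto
$f_*\sHom(A,B)$. By Lemmas 2 and 1(3), there are surjections $A\to B$ \'etale locally
on $U$. So at each geometric point $x$ of $X_U$, the image of $N_x\to\Hom(A_x,B_x)$
contains a surjection. The transposed matrix of linear forms is then injective at
some point of $N_x$. Hence
$$B_x^\vee\otimes\Sym^nN_x^\vee\to A_x^\vee\otimes\Sym^{n+1}N_x^\vee$$
is injective for every $n$. Dualise, and take $M_1=(\Sym^{n+1}N^\vee)^\vee$ and
$M_2=(\Sym^nN^\vee)^\vee$. The ratio of their ranks tends to $1$ as $n$ tends to
infinity.
\end{proof}

\begin{myprop}
Assume that $X_U$ carries a non-zero regular bundle. After shrinking $V$, there are
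non-zero regular bundles $F$ on $X_U$ and $G$ on $X_V$ with $[F]=[G]$ in $K^\circ$.
\end{myprop}
\begin{proof}
Choose regular bundles $F_0$ on $X_U$ and $G_0$ on $X_V$ of the same rank $r>0$. By
Lemma 1(3), after shrinking we have $G_0\otimes G_0\cong G_0^{\oplus r}$ and
$R\otimes G_0\cong G_0^{\oplus\rk R}$. In $K^\circ\otimes\Q$, put $x=[F_0]/r$ and
$y=[G_0]/r$. Then $y^2=y$.

By Lemma 1(3) again, $X^\circ$ is covered by finitely many principal opens of $X_V$,
say $m$, on which $G_0$ and $F_0$ are isomorphic. Clearing denominators gives maps
$\varphi_1,\dots,\varphi_m:G_0\to F_0$ on $X^\circ$ such that at each point one of
them is invertible. The tensor product of their cones is exact. Hence $(x-y)^m=0$.

Choose $P\in\Q[t]$ with $P\equiv0$ modulo $t^m$ and $P\equiv1$ modulo $(t-1)^m$.
Taylor's formula at the idempotent $y$ gives $P(x)=y$. Clearing denominators, we obtain
$$[A]-[B]=c\,y,\qquad c>0,$$
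where $A$ and $B$ are direct sums of positive tensor powers of $F_0$. In particular
$\rk A>\rk B$.

Choose $k\ge1$ with $k\rk A\ge(k+1)\rk B$. By Lemma 4, there is a surjection
$A^{\oplus k}\otimes M_1\to B^{\oplus(k+1)}\otimes M_2$ for which the ranks $m_i$ of
$M_i$ satisfy $d=(k+1)m_2-km_1\ge0$. Let $K$ be its kernel, and put
$F_1=R\otimes(K\oplus A^{\oplus d})$. Shrink $V$ so that \eqref{absorb} holds for
$M_1$ and $M_2$. Then, in $K^\circ\otimes\Q$,
$$[F_1]=(k+1)m_2\,\big([R\otimes A]-[R\otimes B]\big)=(k+1)m_2\,c\,\rk(R)\,y.$$
So suitable multiples $F$ of $F_1$ and $G$ of $G_0$ have the same class in $K^\circ$.
\end{proof}

From now on, we fix $a_1,\dots,a_m\in\Gamma(V,\cO)$ such that $V^\circ$ is the union
of the $V_{a_i}$. The stacks $X_{V_{a_i}}$ and their intersections are elementary. By
Lemma 1(1), the alternating \v Cech complex of this cover computes the cohomology of
any regular bundle on $X^\circ$. Hence this cohomology vanishes in degrees $\ge m$,
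and each class of positive degree is killed by a power of each $a_i$.

\begin{myprop}
Let $S\ne0$ and $B$ be regular bundles on $X^\circ$ with $[B]=[S]$ in $K^\circ$. Then
there is an exact sequence
$$0\to S^{\oplus n_d}\to\dots\to S^{\oplus n_0}\to B\to0.$$
\end{myprop}
\begin{proof}
Let $\tau_n=(\Lambda^m\cO^m\to\dots\to\Lambda^1\cO^m)$ be the truncated Koszul complex
of $a_1^n,\dots,a_m^n$, placed in degrees $\le0$. It resolves $\cO$ on $X^\circ$. For
bounded complexes $P,Q$ of regular bundles, the colimit of the complexes
$\Hom^\bullet(\tau_n\otimes P,Q)$ is the \v Cech complex of $\sHom^\bullet(P,Q)$. So
every morphism $P\to Q$ in the derived category is represented by a map of complexes
$\tau_n\otimes P\to Q$.

Let $\cD$ be the full subcategory of the derived category formed by the objects
isomorphic to bounded complexes of regular bundles. Define $\cT\subset\cD$ in the same
way, using only sums of copies of $S$. Both are triangulated by the preceding
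paragraph.

Any regular bundle $E$ is a quotient of a sum of copies of $S$, by Lemma 1(2) and
clearing denominators. So there is an exact sequence
$0\to K\to P_m\to\dots\to P_0\to E\to0$ where the $P_i$ are such sums. As
$\Ext^{m+1}(E,K)=0$, the bundle $E$ is a direct summand of $P_\bullet$ in $\cD$. Hence
$\cT$ is dense in $\cD$, that is, every object of $\cD$ is a summand of an object of
$\cT$. By a theorem of Thomason \cite[Theorem 2.1]{Tho}, an object belongs to a
strictly full dense triangulated subcategory if and only if its class comes from that
subcategory. So $B\in\cT$.

It remains to move the complex representing $B$ to degrees $\le0$. Let $\cR$ be the
class of regular bundles having a resolution as in the statement. Consider an exact
sequence $0\to B_1\to B_2\to B_3\to0$ of regular bundles.

If $B_1,B_3\in\cR$, or if $B_1,B_2\in\cR$, represent $B_3\to B_1[1]$, or
$B_1\to B_2$, by a map of complexes as above. The shifted cone in the first case, and
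the cone in the second, is a resolution of the third bundle.

Suppose now that $B_2,B_3\in\cR$. Choose $n$ such that all the $a_i^n$ kill the class
of the sequence. The fibre product of $B_2$ and $(a_i^n):B_3^{\oplus m}\to B_3$ is
then isomorphic to $B_1\oplus B_3^{\oplus m}$. It is also an extension of $B_2$ by
$B_3\otimes\ker(\cO^m\to\cO)$, and this last bundle is in $\cR$ by the Koszul complex.
By the two cases already treated, $B_1\oplus B_3^{\oplus m}\in\cR$, and then
$B_1\in\cR$.

Thus if two terms of the sequence are in $\cR$, so is the third. Apply this to the
cycles and boundaries of a bounded complex of sums of copies of $S$ representing $B$.
We get $B\in\cR$.
\end{proof}

\section{Transformation under exact sequences}
In this section, we prove Property C and then the results stated in the introduction.

Take $F$ and $G$ as in Proposition 2. They have the same rank. We apply Proposition 3
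three times: to resolve $G$ by copies of $F$, to resolve $F$ by copies of $G$, and to
resolve $F^\vee$ by copies of $G^\vee$. The second resolution and the dual of the third
give short exact sequences of regular bundles on $X^\circ$
\begin{equation}\label{chain}
0\to F_{l+1}\to G^{\oplus n_l}\to F_l\to0\qquad(l\in\mathbb Z),
\end{equation}
with $F_0=F$ and $F_l=0$ for $|l|$ large. We call \emph{basic} the sequences
\eqref{chain}, the short exact sequences of the first resolution, and the duals of all
of these. Only finitely many of them are non-zero.

\begin{mylem}
There are a bundle $W$ on $Y$ and a map $t:W\to\cO_Y$, surjective over $U$, with the
following property. For each basic sequence $0\to K\to A\to B\to0$, the map
$1\otimes t:B\otimes W\to B$ lifts to $A$.
\end{mylem}
\begin{proof}
Choose $n$ such that the $a_i^n$ kill the classes of all the basic sequences. Let
$\cI$ be a power of the ideal of $Z$ with $\cI\cO_V\subset(a_1^n,\dots,a_m^n)$. Choose
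a surjection $t:W\to\cI$. Composing with the trace $W\otimes R\otimes R^\vee\to W$, we
may assume that $W$ is regular on $V$. By Lemma 1(1), we can write $t=\sum a_i^nt_i$ on
$V$ with $t_i\in\Gamma(V,W^\vee)$. So $t$ kills all the classes.
\end{proof}

Put $w=\rk W$ and $\nu=2^w+2$. We shrink $V$ for the last time, so that \eqref{absorb}
holds for all the $\Lambda^iW$.

We now allow non-negative rational multiplicities. We write direct sums additively, and
call $\sum q_iB_i$ extendable if $\bigoplus B_i^{\oplus Nq_i}$ is extendable for $N$
sufficiently divisible.
\begin{mydef}
Let $P,P'$ be two such combinations of regular bundles on $X^\circ$, of the same rank.
We write $P\mv P'$ if, for every rational $q\ge0$ and every combination $C$, the
extendability of $qP+C$ implies that of $qP'+C$.
\end{mydef}
The relation $\mv$ is reflexive and transitive. It is compatible with sums, positive
rational multiples and duality.

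\begin{mylem}
$(1)$ If $E$ is an extension of $B$ by $B$, then $B\mv\frac12E$.
\\
$(2)$ If $0\to K\to A\to B\to0$ is basic, then
$$A+B\mv\tfrac1\nu K+(1-\tfrac1\nu)A+(1+\tfrac1\nu)B,$$
$$K+A\mv(1+\tfrac1\nu)K+(1-\tfrac1\nu)A+\tfrac1\nu B.$$
\end{mylem}
\begin{proof}
The bundle $E^{\oplus a}\oplus C^{\oplus2}$ is a self-extension of
$B^{\oplus a}\oplus C$. So (1) follows from Proposition 1.

For (2), it is enough by duality to prove the first relation. Suppose that
$P=(A\oplus B)^{\oplus a}\oplus C$ is extendable. Define a surjection
$\psi:P\oplus P\to P$ as follows. On the first copy it maps $A^{\oplus a}$ onto
$B^{\oplus a}$ and kills the other summands. On the second copy it is the identity on
$A^{\oplus a}\oplus C$ and kills $B^{\oplus a}$. Then
$$\ker\psi=K^{\oplus a}\oplus B^{\oplus2a}\oplus C.$$
By Lemma 5, the map $1\otimes t:P\otimes W\to P$ lifts through $\psi$. So the fibre
product $Q$ of these two maps is isomorphic to $\ker\psi\oplus(P\otimes W)$.

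The Koszul complex of $t$ is exact on $U$. Let $T_i\subset\Lambda^iW$ be its bundles of
cycles, so that $T_w=0$. The bundle
$D=P^{\oplus2}\oplus\bigoplus_{i=1}^wP\otimes T_i$ is extendable. The direct sum of the
exact sequences
\begin{gather*}
0\to P^{\oplus2}\to P^{\oplus2}\to0\to0,\qquad
0\to P\otimes T_1\to Q\to P^{\oplus2}\to0,\\
0\to P\otimes T_i\to P\otimes\Lambda^iW\to P\otimes T_{i-1}\to0\qquad(2\le i\le w)
\end{gather*}
is a self-extension of $D$. By Proposition 1 its middle term is extendable. By
\eqref{absorb}, this middle term becomes isomorphic to
$\ker\psi\oplus P^{\oplus(\nu-1)}$ after tensoring both with $R$. Hence
$$aK+a(\nu-1)A+a(\nu+1)B+\nu C$$
is extendable. Dividing by $\nu$ gives the result.
\end{proof}

The next lemma says that a small part of a bundle $S$ can be exchanged for a bundle
resolved by $S$, without producing any other summand.

\begin{mylem}
Let $0\to B_{l+1}\to S^{\oplus n_l}\to B_l\to0$, for $0\le l\le d$, be basic sequences
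with $S\ne0$ and $B_{d+1}=0$. Put $\rho=\rk B_0/\rk S$. Then, for all sufficiently
small rational $\varepsilon>0$,
$$S\mv(1-\varepsilon\rho)S+\varepsilon B_0.$$
\end{mylem}
\begin{proof}
We argue by induction on $d$. For $d=0$, the bundle $B_0$ is a multiple of $S$. So
assume that the statement holds for $B_1,\dots,B_d$.

Fix $i$. The sum of the given sequences for $l\ge i$ and of $0\to B_i\to B_i\to0\to0$
is a self-extension of $\bigoplus_{l\ge i}B_l$. By Lemma 6(1),
\begin{equation}\label{half}
\sum_{l\ge i}B_l\mv\tfrac12B_i+\tfrac12\Big(\sum_{l\ge i}n_l\Big)S.
\end{equation}

Start from $S$ and let $\delta>0$ be small. We do not write the coefficient of $S$,
which is determined by the rank. By induction we can produce $\delta B_1$. By the
second relation of Lemma 6(2), we pass to
$$\frac\delta\nu B_0+\beta B_1,\qquad\beta=\delta\Big(1+\frac1\nu\Big).$$
Now produce $\beta(B_2+\dots+B_d)$ by induction, and apply $\beta$ times the relation
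\eqref{half} with $i=1$. The effect is to replace $\beta$ by $\beta/2$. After a number
of repetitions depending only on $\nu$, we have $\beta\le\delta/\nu$.

Produce $\beta(B_2+\dots+B_d)$ once more, and apply $\beta$ times the relation
\eqref{half} with $i=0$. Apart from a multiple of $S$, what remains is
$(\delta/\nu-\beta/2)B_0$. This coefficient is a fixed positive multiple of $\delta$.
All the amounts used are proportional to $\delta$, so the coefficient of $S$ stays
large enough for every step when $\delta$ is small.
\end{proof}

\begin{myprop}
The bundle $G$ is extendable.
\end{myprop}
\begin{proof}
Lemma 7 applies with $S=G$ to each $F_l$ with $l>0$. Its dual applies to each $F_l$
with $l<0$. So there is a constant $c$ such that, for all rational
$0<\varepsilon\le\varepsilon_0$,
$$G\mv(1-c\varepsilon)G+\varepsilon\sum_{l\ne0}F_l.$$
The sum of all the sequences \eqref{chain} is a self-extension of $\bigoplus_lF_l$
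whose middle term is a multiple of $G$. By Lemma 6(1), and comparing ranks, we get
\begin{equation}\label{eat}
\varepsilon F+G\mv(1+\varepsilon)G\qquad(0<\varepsilon\le\varepsilon_0).
\end{equation}
On the other hand, Lemma 7 with $S=F$ gives $F\mv(1-\delta)F+\delta G$ for some
$\delta>0$. By \eqref{eat}, the summand $\delta G$ converts any amount of $F$ up to
$\varepsilon_0\delta$ into $G$, and it is still present afterwards. Finitely many
repetitions give $F\mv G$. Since $F$ is extendable, so is $G$.
\end{proof}

\begin{proof}[Proof of Theorem 1]
The relative inertia of $f$ is finite. So $f$ has a relative coarse moduli space
$X\to Y'\to Y$ \cite[Theorem 3.1]{AOV}. The first map is proper, quasi-finite and a
universal homeomorphism. The second is representable, separated and quasi-finite,
hence quasi-affine by Zariski's main theorem. Thus $Y'$ has the resolution property,
and we may replace $Y$ by $Y'$.

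We claim that $X$ carries a regular bundle of positive rank. Let $U\subset Y$ be
maximal among the open substacks, possibly empty, for which $X_U$ carries one. Suppose
$U\ne Y$, and place ourselves in the situation of Section 3.

If $X^\circ$ is empty, take regular bundles of the same positive rank on $X_U$ and
$X_V$. Otherwise, Proposition 4 gives a non-zero bundle $M$ on $Y$ such that the
regular bundle $G\otimes M$ on $X_V$ is isomorphic, on $X^\circ$, to a regular bundle
on $X_U$.

The morphism $X_V\to X$ is \'etale, and it is an isomorphism over the reduced
complement of $X_U$. So in both cases the two bundles glue \cite[Theorem A]{Ryd}. We
obtain a regular bundle over $U\cup j(V)$, which contains $z$. This contradicts the
maximality of $U$ and proves the claim.

Let $E$ be such a bundle and let $\cF$ be a coherent sheaf on $X$. The evaluation map
$$E\otimes f^*f_*(E^\vee\otimes\cF)\to\cF$$
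is surjective, as one checks \'etale locally on $Y$ by Lemmas 2 and 1(2). The sheaf
$f_*(E^\vee\otimes\cF)$ is a quotient of a vector bundle $N$ on $Y$. Hence $\cF$ is a
quotient of $E\otimes f^*N$.
\end{proof}

\begin{proof}[Proof of Corollary 1]
The morphisms in (1) and (2) are proper and quasi-finite. So these two statements
follow from Theorem 1 and the Totaro--Gross theorem.

For (3), the Kummer sequence in the fppf topology lifts a class $\alpha\in\Br'(Y)$ to
a $\mu_n$-gerbe $X\to Y$. The proof of Theorem 1 gives a regular bundle $E$ on $X$ of
rank $r>0$. Its fibres restrict to free representations of $\mu_n$. So the summand
$E_1$ of weight one has rank $r/n>0$. Then $\sHom(E_1,E_1)$ descends to an Azumaya
algebra on $Y$ representing $\alpha$ (see \cite[Theorem 3.6]{EHKV}, and \cite{Ma1} for
the case of a stack).
\end{proof}

\begin{myrem}
{\rm
One cannot drop the separatedness of $f$ in Theorem 1. The affine plane with a doubled
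origin is quasi-finite over the plane, and its diagonal is not affine. One cannot drop
the hypothesis in Corollary 1(3) either, because of the non-separated surface with
$\Br\ne\Br'$ constructed in \cite{EHKV}.

Our argument does not cover a base $Y$ with stabilisers of positive dimension. The
finiteness of the stabilisers is used to find the neighbourhoods of Lemma 2 and the
bundle $R$ of Lemma 3. Without \eqref{absorb}, the constant $\nu$ is replaced by a
representation of the stabiliser, and the repetition of \eqref{eat} need not terminate.
We do not know whether $\Br=\Br'$ holds for every quotient of a quasi-affine complex
variety by $\GL_N$.
}
\end{myrem}

\end{document}
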